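\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}

\newcommand{\ind}{\operatorname{ind}}
\newcommand{\sys}{\operatorname{sys}}
\newcommand{\E}{\mathcal E}
\newcommand{\RP}{{\mathbb R}P^2}
\newcommand{\T}{{\mathbb T}^2}

\title[Uniform geometry of maximal metrics]
{Uniform geometry of the metrics with greatest least eigenvalue on closed surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a closed surface of negative Euler characteristic, orientable or
not. Let $g$ be a metric which maximizes the product of the area and the least
positive eigenvalue $\lambda_1$ of the Laplacian, scaled so that
$\lambda_1(M,g)=2$, and let $h$ be the hyperbolic metric conformal to $g$. We
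prove that
$$\sys(M,h)\ge c,\qquad \lambda_1(M,h)\ge c,\qquad g\le C\,h,$$
where $c$ and $C$ are positive constants which do not depend on $M$. Thus the
maximizing conformal classes of all topological types form a family of
expanders with bounded geometry. We also show that the maximum increases from
genus $\gamma$ to genus $\gamma+1$ by an amount between $c$ and
$C\log(\gamma+2)$. The proofs compare the cost of cutting a surface with the
gain obtained by inserting a handle or a cross-cap in a disc.
\end{abstract}

\maketitle

\section{Introduction and statement of main results}

For a Riemannian metric $g$ on a closed connected surface $M$, let
$\lambda_1(M,g)$ be the least positive eigenvalue of the Laplacian and
$A(M,g)$ the area. Their product is invariant under scaling. It is bounded in
terms of the topology of $M$, by Yang and Yau \cite{YY} in the orientable case
and by Li and Yau \cite{LY} and Karpukhin \cite{K} in the non-orientable one.
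We may therefore set
$$\Lambda(M,[h])=\sup_{g\in[h]}\lambda_1(M,g)A(M,g),\qquad
\Lambda(M)=\sup_{[h]}\Lambda(M,[h]),$$
where $[h]$ denotes a conformal class. In their work on the Klein bottle
$\mathbb K$, El Soufi, Giacomini and Jazar \cite{EGJ} single out three problems:
\begin{enumerate}
\item to describe the dependence of $\Lambda(M)$ on the genus;
\item to compute $\Lambda(M)$;
\item to decide whether there are maximal metrics, that is, metrics realizing
$\Lambda(M)$, and to describe them.
\end{enumerate}

The second problem has been solved for five surfaces. One has
$$\Lambda({\mathbb S}^2)=8\pi,\quad \Lambda(\RP)=12\pi,\quad
\Lambda(\T)=\frac{8\pi^2}{\sqrt3},\quad
\Lambda(\mathbb K)=12\pi E(2\sqrt2/3),$$
with smooth maximal metrics (see \cite{H}, \cite{LY}, \cite{N} and
\cite{JNP,EGJ}, as well as \cite{CKM}). The value for the orientable surface of
genus two is $16\pi$ \cite{NS}. As for the first problem, $\Lambda(M)$ is
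nondecreasing in the genus and grows linearly \cite{CE}. Estimates of the rate
can be found in \cite{HM,R}.

The existence of maximal metrics, possibly with conical singularities, was
reduced in \cite{P1,MS} to the strict inequalities
\begin{equation}\label{strict}
\Lambda(M\#\T)>\Lambda(M),\qquad \Lambda(M\#\RP)>\Lambda(M).
\end{equation}
The problem was then settled by Petrides \cite{P2} for orientable surfaces and
by Karpukhin, Petrides and Stern \cite{KPS} in general. These results prevent a
maximizing sequence on a given surface from degenerating. They give no control
which is uniform in the surface, and the same is true of the stability theorems
of \cite{KNPS}.

\medskip

{\it Can the maximal metrics degenerate as the topology grows?}

\medskip

Our main result excludes short geodesics, bottlenecks and concentration of
area. We write $\sys(M,h)$ for the length of a shortest closed geodesic of a
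hyperbolic metric $h$.

\begin{theorem}\label{main}
There are absolute constants $c,C>0$ with the following property. Let $M$ be a
closed surface with $\chi(M)<0$, let $g$ be a maximal metric on $M$ with
$\lambda_1(M,g)=2$, and let $h$ be the hyperbolic metric conformal to $g$. Then
$$\sys(M,h)\ge c,\qquad \lambda_1(M,h)\ge c,\qquad g\le C\,h.$$
Moreover, the diameters of $h$ and $g$ are at most $C\log(1+|\chi(M)|)$.
\end{theorem}

Recall that $g$ is induced by a branched minimal immersion of $M$ into a unit
sphere. The third inequality says that this immersion is Lipschitz with respect
to $h$, with a constant independent of the genus and of the dimension of the
sphere.

Theorem \ref{main} is deduced from a statement about arbitrary conformal
classes. Define the \emph{deficit} of a closed hyperbolic surface $(M,h)$ by
$$\mathcal D(h)=\Lambda(M)-\Lambda(M,[h])\ge0 .$$

\begin{theorem}\label{deficit}
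There are absolute constants $\varepsilon,\delta,C>0$ such that every closed
hyperbolic surface $(M,h)$ has the following properties.
\begin{enumerate}
\item If $h$ has $N$ primitive closed geodesics of length at most
$\varepsilon$, then $\mathcal D(h)\ge\delta N$.
\item If $\lambda_1(M,h)\le\varepsilon$, then $\mathcal D(h)\ge\delta$.
\item If $\mathcal D(h)<\delta$, then every metric $g\in[h]$ which realizes
$\Lambda(M,[h])$ and has $\lambda_1(M,g)=2$ satisfies $g\le C\,h$.
\end{enumerate}
\end{theorem}

The linear dependence on $N$ is optimal, since $N$ can be comparable to
$|\chi(M)|$ while $\mathcal D(h)\le\Lambda(M)\le C|\chi(M)|$.

The same method controls $\Lambda$ from one genus to the next. Let
$\Sigma_\gamma$ be the orientable surface of genus $\gamma$, and $N_\gamma$ the
connected sum of $\gamma$ projective planes.

\begin{theorem}\label{steps}
There are absolute constants $c,C>0$ such that
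$$\begin{array}{ll}
c\le\Lambda(\Sigma_{\gamma+1})-\Lambda(\Sigma_\gamma)\le C\log(\gamma+2)
&\hbox{for all }\gamma\ge0,\\[4pt]
c\le\Lambda(N_{\gamma+1})-\Lambda(N_\gamma)\le C\log(\gamma+2)
&\hbox{for all }\gamma\ge1.
\end{array}$$
\end{theorem}

It is worth observing that Theorem \ref{main} cannot follow from the leading
term of $\Lambda(M)$ in large genus. Attaching a tiny handle to a maximal metric
on $\Sigma_{\gamma-1}$ gives conformal classes on $\Sigma_\gamma$ with
arbitrarily small systole. By Theorem \ref{steps} their deficit is
$O(\log\gamma)$, which is negligible compared with $\Lambda(\Sigma_\gamma)$. All
our estimates must therefore be additive, with errors independent of the total
area.

In Section 2 we replace metrics by Schr\"odinger potentials of index one, which
are allowed to change sign, as in \cite{GNS,KNPP}. We then bound the mass lost
when the surface is cut along a system of curves. The idea of the cutting
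estimate is due to Kang \cite{Kang}, who compared a long torus with the sphere
in this way. Limits of $\Lambda(M,[h])$ under pinching, for fixed $M$, were
computed in \cite{P1,KM}.

In Section 3 we show that the topology removed by a cut can be put back
elsewhere with a definite gain, which is a uniform version of (\ref{strict}).
Small handles and cross-caps are also the tool of \cite{P2,KPS}. Our argument is
a direct comparison of quadratic forms inside one disc. It does not involve the
first eigenspace, whose dimension is not controlled. The theorems follow by
weighing this gain against the cost of the cut.

\section{Preliminaries: reduction of the problem}

Throughout, $c$ and $C$ denote positive absolute constants, and
$\Delta=\operatorname{div}\operatorname{grad}$. We write $D$ for the unit disc of
$\mathbb C$. A \emph{conformal disc} in $M$ is a conformal embedding of a
neighborhood of $\overline D$.

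A \emph{potential} on $(M,[h])$ is a density $V\,dA$, where $V$ is a bounded
measurable function of arbitrary sign. When we change the metric conformally, or
pass to a conformal coordinate, we rescale $V$ so that $V\,dA$ is unchanged. Set
$$Q_V(u)=\int_M\left(|du|^2-Vu^2\right)dA,\qquad m(V)=\int_MV\,dA .$$
The index $\ind(V)$ is the largest dimension of a subspace of $H^1(M)$ on which
$Q_V$ is negative definite. For a smooth metric $g$, the potential
$\lambda_1(M,g)\,dA_g$ has index one and mass $\lambda_1(M,g)A(M,g)$.

We will use the following known results.

\begin{itemize}
\item[(A)] (\cite{P1}; see also \cite{KNPP,KS}.) The supremum $\Lambda(M,[h])$ is
realized by a metric which is smooth outside finitely many conical points. Any
such metric, scaled so that $\lambda_1=2$, equals $\frac12|d\Phi|_h^2\,h$, where
$\Phi$ is a smooth harmonic map into a unit sphere whose components are first
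eigenfunctions. Hence $V=|d\Phi|^2$ has index one and mass $\Lambda(M,[h])$. We
call $V$ an \emph{optimal potential}.

\item[(B)] (\cite{CE}.) One has $\Lambda(\Sigma_\gamma)\ge c\,\gamma$.

\item[(C)] (Collar theorem, \cite[Chapter 4]{B}, applied to the orientation cover
if necessary.) There is an absolute $\varepsilon_1>0$ such that the primitive
closed geodesics of length $\ell\le\varepsilon_1$ on a closed hyperbolic surface
are simple, are at most $3|\chi(M)|$ in number, and have disjoint collars. A
collar is conformal to $(\mathbb R/2\pi\mathbb Z)\times(-L,L)$ with
$L\ge1/\ell$. For a one-sided geodesic it is conformal to the quotient of this
cylinder by $(x,y)\mapsto(x+\pi,-y)$. Outside the parts $\{|y|<L-1\}$ of the
collars, the injectivity radius is at least $c$.

\item[(D)] (\cite[\S2.2]{BZ}, again applied to the orientation cover if
necessary.) A compact connected hyperbolic surface $S$ with smooth boundary, of
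area $a$ and boundary length $\ell$, satisfies $\ell^2\ge a^2+4\pi\chi(S)a$. In
particular, $a\le\ell+4\pi\max(0,-\chi(S))$.
\end{itemize}

The first lemma is known \cite{GNS,KNPP}. We include a proof, since potentials
which change sign are essential below.

\begin{lemma}\label{signed}
If $\ind(V)=0$, then $m(V)\le0$. If $\ind(V)\le1$, then $m(V)\le\Lambda(M,[h])$.
\end{lemma}

\begin{proof}
The first assertion follows from $Q_V(1)=-m(V)$. For the second one we may
assume $m(V)>0$.

Suppose first that $V\ge0$. Then
$$\min_{b\in\mathbb R}\int V(u-b)^2\le\int|du|^2\qquad\hbox{for all }u\in H^1(M),$$
for otherwise $1$ and $u$ would span a negative plane. The best constant in this
inequality depends continuously on $V\in L^2$, because $H^1\subset L^4$. For $V$
smooth and positive it equals $1/\lambda_1(M,Vh)$. Approximating $V$ by such
functions, we get $m(V)\le\Lambda(M,[h])$.

In general, let $\psi$ minimize $\int(\frac12|d\psi|^2+V\psi)$ among nonnegative
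functions. The functional is coercive there, since $m(V)>0$. By the regularity
theory of the obstacle problem \cite[Chapter IV]{KSt}, $\psi\in W^{2,p}$ for all
finite $p$. Moreover, $V':=V-\Delta\psi$ is nonnegative, bounded, and vanishes on
$\Omega=\{\psi>0\}$. Clearly $m(V')=m(V)$.

Given $u\in H^1(M)$, let $\tilde u$ minimize the Dirichlet integral in
$u+H^1_0(\Omega)$. The function $\psi$ is Lipschitz and vanishes outside
$\Omega$, so $\psi\tilde u\in H^1_0(\Omega)$ and
$\int d\tilde u\cdot d(\psi\tilde u)=0$. This gives
$\int\tilde u^2\Delta\psi=2\int\psi|d\tilde u|^2\ge0$. Therefore
$$Q_{V'}(u)\ge Q_{V'}(\tilde u)=Q_V(\tilde u)+\int\tilde u^2\Delta\psi
\ge Q_V(\tilde u).$$
As $u\mapsto\tilde u$ is linear, $\ind(V')\le1$, and the first case applies to
$V'$.
\end{proof}

The next lemma is the usual rescaling argument for harmonic maps \cite{S}. Note
that its constants do not depend on the dimension of the target.

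\begin{lemma}\label{pick}
Let $\Phi$ be a harmonic map from $D$ to a unit sphere, let $V=|d\Phi|^2$, and
let $0<\nu\le\frac14$. If $V(0)\ge8\nu$, then $\{|z|\le\frac34\}$ contains a disc
on which, after rescaling it to $D$,
$$V\le4\nu\qquad\hbox{and}\qquad\int_{|z|<1/4}V\ge\frac{\pi\nu}{32}.$$
In particular, if $\int_DV<\pi/128$, then $V(0)<2$.
\end{lemma}

\begin{proof}
From $\Delta\Phi=-V\Phi$ and $|\Phi|=1$ we get
$\Delta V=2|\nabla^2\Phi|^2-2V^2\ge-2V^2$. Let $z_1$ maximize
$(\frac34-|z|)^2V(z)$ on $\{|z|\le\frac34\}$, and put
$\sigma=\frac12(\frac34-|z_1|)$. Then $\sigma^2V(z_1)\ge\nu$, and
$V\le4V(z_1)$ on $\{|z-z_1|\le\sigma\}$.

Rescale the disc of center $z_1$ and radius $\sqrt{\nu/V(z_1)}\le\sigma$ to $D$.
Now $V(0)=\nu$ and $V\le4\nu$, so $V+8\nu^2|z|^2$ is subharmonic. Hence the mean
of $V$ on $\{|z|<\frac14\}$ is at least $\nu-\nu^2/4\ge\nu/2$. The last assertion
is the case $\nu=\frac14$.
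\end{proof}

We now come to the cutting estimate, which extends the argument of
\cite[Theorem 3.1]{Kang}. Let $\Gamma\subset M$ be a finite union of disjoint
smooth simple closed curves. Cutting along $\Gamma$ gives compact connected
surfaces $P_1,\dots,P_s$. Let $M_i$ be the closed surface obtained by gluing a
disc to each boundary circle of $P_i$. We call $M_1,\dots,M_s$ the
\emph{pieces} of $\Gamma$.

\begin{proposition}\label{cut}
Let $V$ be a potential on $M$ with $\ind(V)\le1$.
\begin{itemize}
\item[(a)] Let $\eta:M\to[0,1]$ be smooth and vanish near $\Gamma$. Then there is
an index $i$ such that
$$m(V)\le\Lambda(M_i)+\int_M|d\eta|^2+\int_M(1-\eta^2)V,$$
and such that $\int_{P_l}\eta^2V\le\int_{P_l}|d\eta|^2$ for every $l\ne i$.

\item[(b)] Let $\Gamma_1,\Gamma_2$ be two systems of curves. Let
$\theta_1,\theta_2:M\to[0,\pi/2]$ be smooth functions with disjoint supports,
with $\theta_k=\pi/2$ near $\Gamma_k$. Then, for one value of $k$, the index $i$
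given by {\rm(a)} for $\Gamma_k$ and $\eta=\cos\theta_k$ satisfies
$$m(V)\le\Lambda(M_i)+\int_M|d\theta_k|^2 .$$
\end{itemize}
\end{proposition}

\begin{proof}
(a) Give each $M_l$ a smooth metric which agrees with that of $M$ near the
support of $\eta$. Put $W=\eta^2V+\eta\Delta\eta$, extended by zero to the
disjoint union of the $M_l$. If $v$ is an $H^1$ function on this union, then
$\eta v\in H^1(M)$, and an integration by parts gives
$$Q_V(\eta v)=\int\eta^2|dv|^2-\int Wv^2\le Q_W(v).$$
Hence the indices of $W$ on the $M_l$ add up to at most one. Choose $i$ so that
the index is zero on $M_l$ for $l\ne i$. The mass of $W$ on $M_l$ is
$\int_{P_l}(\eta^2V-|d\eta|^2)$. By Lemma \ref{signed} it is nonpositive for
$l\neq i$, and at most $\Lambda(M_i)$ for $l=i$. Summing over $l$ proves (a).

(b) The functions $\sin\theta_1$ and $\sin\theta_2$ have disjoint supports, so
$Q_V(\sin\theta_k)\ge0$ for one value of $k$. This means that
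$\int(1-\eta^2)V\le\int|d\sin\theta_k|^2$. It remains to note that
$|d\cos\theta_k|^2+|d\sin\theta_k|^2=|d\theta_k|^2$.
\end{proof}

On a flat cylinder of circumference $2\pi$ and length $L$ there is a smooth
compactly supported function $\theta$, with values in $[0,\pi/2]$ and equal to
$\pi/2$ near the middle circle, such that
\begin{equation}\label{theta}
\int|d\theta|^2\le 70/L .
\end{equation}
Indeed, the piecewise affine profile has energy $2\pi^3/L<63/L$.

Proposition \ref{cut} bounds $\Lambda(M,[h])$ by $\Lambda(M_i)$ plus the cost of
the cut. Our problem is thus reduced to bounding $\Lambda(M)-\Lambda(M_i)$ from
below in terms of the topology which has been removed.

\section{Study of the surgeries: proof of results}

The required lower bound is given by the following

\begin{proposition}\label{gap}
There is an absolute constant $\delta_0>0$ such that, for every closed surface
$M$,
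$$\Lambda(M\#\RP)\ge\Lambda(M)+\delta_0,\qquad
\Lambda(M\#\T)\ge\Lambda(M)+\delta_0 .$$
\end{proposition}

Suppose that $M_i$ is a piece of a system of curves in $M$, and that
$j:=\chi(M_i)-\chi(M)\ge1$. If $M$ is orientable, so is $M_i$, and $M$ is obtained
from $M_i$ by adding $j/2$ handles. Otherwise $M$ is obtained from $M_i$ by adding
$j$ cross-caps. In both cases Proposition \ref{gap} yields
\begin{equation}\label{iter}
\Lambda(M)\ge\Lambda(M_i)+\tfrac12\,\delta_0\,j .
\end{equation}

We prove Proposition \ref{gap} in the first three subsections, and then derive the
theorems.

\subsection{Two model surfaces}\label{models}

Let $G_1$ be the annulus $\{\frac12\le|z|\le1\}$ with $z$ and $-z$ identified on
the inner circle. It is a M\"obius band. Let $G_2$ be $\overline D$ with the open
square $(-\frac14,\frac14)^2$ removed and the opposite sides of this square
identified by translations. It is a torus with one hole. Both surfaces carry a
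smooth conformal structure, are bounded by the unit circle, and are invariant
under the rotation of angle $\pi/2$. Let $G$ be either of them.

For $f\in H^{1/2}$ on a circle, let $\E(f)$ be the Dirichlet integral of its
harmonic extension to the interior. It is also the least Dirichlet integral of an
extension to the exterior, and it is invariant under scaling. Let $\E_G(f)$ be the
least Dirichlet integral of an extension of $f$ to $G$. For $0\le t\le\frac14$, set
$$\Psi_t(\varphi)=\min_f\ \Big(\E_G(f)-\E(f)+2(1-t)\,\E(f-\varphi)\Big).$$
The expression to be minimized is coercive in $f$ modulo constants. So the minimum
exists, and $\Psi_t$ is a quadratic form on $H^{1/2}$ modulo constants. Taking
$f=0$ gives $\Psi_t\le2\E$. On the other hand,
$-\E(f)+\frac32\E(f-\varphi)\ge-3\E(\varphi)$. Hence the associated bilinear form
satisfies
\begin{equation}\label{bounded}
|\Psi_t(\varphi,\varphi')|\le3\sqrt{\E(\varphi)\E(\varphi')} .
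\end{equation}

\begin{lemma}\label{model}
There are absolute constants $t\in(0,\frac14]$ and $a>0$ such that, for both
models, $\Psi_t(\varphi)\ge a\,\E(\varphi)$ whenever $\varphi$ is the trace of a
linear function.
\end{lemma}

\begin{proof}
By coercivity, the minimizer satisfies $\E(f-\varphi)\le C\E(\varphi)$, so that
$\Psi_t\ge\Psi_0-Ct\,\E$. By the symmetry of $G$, the restriction of $\Psi_0$ to
linear functions is a multiple of $\E$. It is enough to show that this multiple is
positive.

For $G_1$ the problem splits into Fourier modes. A first mode is odd, so its
extension vanishes on the inner circle, and $\E_G=\frac53\E$ on first modes. The
multiple is $\min_x\big(\frac23x^2+2(x-1)^2\big)=\frac12$.

For $G_2$ we use complex valued functions, with $\varphi=e^{i\vartheta}$. Let
$f=\sum f_ne^{in\vartheta}$, and let $F$ be its harmonic extension to $G_2$. One has
$|dF|^2=2\operatorname{Jac}F+4|\partial_{\bar z}F|^2$. By Stokes' formula,
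$$\E_G(f)=2\pi\sum n|f_n|^2+4\int|\partial_{\bar z}F|^2,\qquad
\hbox{while}\qquad\E(f)=2\pi\sum|n||f_n|^2 .$$
Consequently $\Psi_0(\cos\vartheta)+\Psi_0(\sin\vartheta)$ is the minimum over $f$ of
$$4\pi|f_1-1|^2+4\pi\sum_{n\ge2}n|f_n|^2+4\int|\partial_{\bar z}F|^2 .$$
If this minimum were zero, $F$ would be holomorphic, and would extend to
$\{|z|>1\}$ as $z+\sum_{n\le0}f_nz^n$. We would obtain a meromorphic function with a
single simple pole on the torus $G_2\cup\{|z|\ge1\}\cup\{\infty\}$, which is
impossible.
\end{proof}

From now on $t$ and $a$ are fixed. We also fix $v_0\in(0,1]$ such that
\begin{equation}\label{v0}
v_0\int_Dv^2\le\frac t2\int_D|dv|^2\qquad\hbox{for all }v\in H^1_0(D).
\end{equation}

\subsection{Inserting a model in a disc}

Lemma \ref{model} says that a small copy of $G$ placed at a point $p$ raises the
energy of a solution $w$ of $\Delta w+Vw=0$ by a multiple of $|dw(p)|^2$. The
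identity $\frac12\Delta(w^2)=|dw|^2-Vw^2$ allows us to convert this energy into
mass.

\begin{proposition}\label{insert}
For every $\mu>0$ there is $\delta(\mu)>0$ with the following property. Let $V$ be a
potential on a closed surface $M$ with $\ind(V)\le1$. Suppose that, in some conformal
disc $D\subset M$,
$$0\le V\le v_0\qquad\hbox{and}\qquad\int_{|z|<1/4}V\ge\mu .$$
Then $\Lambda(M\#\RP)$ and $\Lambda(M\#\T)$ are both at least $m(V)+\delta(\mu)$.
\end{proposition}

\begin{proof}
We use two small parameters $0<r<\rho\le\frac18$. First $\rho$ and then $r$ will be
chosen, in terms of $\mu$ only. The constants $C_\rho$ may depend on $\rho$.

\medskip
\noindent\underline{The new surface and the new potential.}
Fix a smooth nonnegative function of integral one supported in $\{|z|<\rho\}$, and let
$\zeta$ be its translate by $p$. Averaging over $|p|<\frac12$, we find such a $p$ with
$\int\zeta V\ge\mu$. Let $B=\{|z-p|<r\}$, and let $M'$ be obtained from $M$ by replacing
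$B$ with a rescaled copy of $G$. According to the model, $M'$ is $M\#\RP$ or $M\#\T$.

Put $s=a\pi r^2$ and $\beta=\mu/2\pi$, and define
$$U_1=s\left(\zeta V+\tfrac12\Delta\zeta-\beta\,\mathbf 1_D\right).$$
Let $U_0$ be equal to $-(V+U_1)$ on $B$, to a constant on $\{r\le|z-p|<2r\}$, and to zero
elsewhere. The constant is chosen so that $\int U_0=0$. For $r$ small in terms of $\rho$,
we have $|U_0|\le C$. Set $U=U_0+U_1$.

The potential $V+U$ vanishes on $B$. Let $V'$ be the potential on $M'$ which equals $V+U$
on $M\setminus B$ and zero on $G$. Then
$$m(V')=m(V)+\int U_1\ge m(V)+s\mu/2 .$$
We will construct a linear map $T:H^1(M')\to H^1(M)$ such that
\begin{equation}\label{domination}
Q_{V'}(u)\ge Q_V(Tu).
\end{equation}
This gives $\ind(V')\le1$, and the proposition follows from Lemma \ref{signed} with
$\delta(\mu)=s\mu/2$.

\medskip
\noindent\underline{The map $T$.}
Given $u\in H^1(M')$, let $\hat u\in H^1(M)$ be equal to $u$ outside $B$ and harmonic in
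$B$. By (\ref{v0}), $Q_V$ is coercive on $H^1_0(D)$. So there is a unique decomposition
$\hat u=w+v$ with $v\in H^1_0(D)$ and $\Delta w+Vw=0$ in $D$, and
$$Q_V(\hat u)=Q_V(w)+Q_V(v).$$
We set $Tu=w$. Let $f$ and $\varphi$ be the traces of $\hat u$ and $w$ on $\partial B$. The
energy of $u$ on $G$ is at least $\E_G(f)$, and that of $\hat u$ on $B$ is $\E(f)$. Hence
$$Q_{V'}(u)\ge\E_G(f)-\E(f)+Q_V(\hat u)-\int U\hat u^2 .$$
Extend $v$ by zero to $\mathbb C$. Its energy on each side of $\partial B$ is at least
$\E(f-\varphi)$. Using (\ref{v0}), we get
$$Q_V(v)\ge\Big(1-\frac t2\Big)\int|dv|^2\ge2(1-t)\,\E(f-\varphi)+\frac t2\int|dv|^2 .$$
Therefore
\begin{equation}\label{key}
Q_{V'}(u)-Q_V(Tu)\ge\Psi_t(\varphi)+\frac t2\int|dv|^2-\int U(w+v)^2 .
\end{equation}

\medskip
\noindent\underline{Estimate of the right-hand side.}
Write $\|\cdot\|$ for the norm of $L^2(D)$. Since $0\le V\le1$, interior elliptic estimates
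bound the $C^{1,1/2}$ norm of $w$ on $\{|z|\le\frac34\}$ by $C\|w\|$.

On $B$ write $w$ as its Taylor polynomial of degree one at $p$ plus a remainder. The trace
of the polynomial has energy $\pi r^2|dw(p)|^2$, and the trace of the remainder has energy
at most $Cr^3\|w\|^2$. By Lemma \ref{model} and (\ref{bounded}),
\begin{equation}\label{e1}
\Psi_t(\varphi)\ge s|dw(p)|^2-Cr^{5/2}\|w\|^2 .
\end{equation}

Next, the identity for $\Delta(w^2)$ gives
$\int(\zeta V+\frac12\Delta\zeta)w^2=\int\zeta|dw|^2$, which is at most
$|dw(p)|^2+C\rho^{1/2}\|w\|^2$. Also,
$\int U_0w^2=\int U_0(w^2-w(p)^2)\le Cr^3\|w\|^2$. Thus
\begin{equation}\label{e2}
\int Uw^2\le s|dw(p)|^2-\left(s\beta-Cs\rho^{1/2}-Cr^3\right)\|w\|^2 .
\end{equation}

Finally, the function $U+s\beta\mathbf 1_D$ is supported in $\{|z|\le\frac34\}$, and its
$L^{4/3}$ norm is at most $C_\rho r^{3/2}$. Moreover, $\|U\|\le C_\rho r$. Since
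$H^1_0(D)\subset L^4$, we obtain, for $r$ small,
\begin{equation}\label{e3}
\begin{split}
\int U(2wv+v^2)&\le C_\rho r^{3/2}\|w\|\,\|dv\|+C_\rho r\|dv\|^2\\
&\le\frac t2\|dv\|^2+C_\rho r^3\|w\|^2 .
\end{split}
\end{equation}

Inserting (\ref{e1}), (\ref{e2}) and (\ref{e3}) in (\ref{key}), we find
$$Q_{V'}(u)-Q_V(Tu)\ge\left(a\pi r^2(\beta-C\rho^{1/2})-C_\rho r^{5/2}\right)\|w\|^2 .$$
Choose $\rho$ with $C\rho^{1/2}\le\beta/2$, and then $r$ so small that the bracket is
nonnegative. This proves (\ref{domination}).
\end{proof}

\subsection{Proof of Proposition \ref{gap}}

For any smooth metric $g$, the potential $\lambda_1(M,g)\,dA_g$ satisfies the hypothesis of
Proposition \ref{insert} in a small disc, for some $\mu>0$. This has two consequences.

First, adding a handle or a cross-cap never decreases $\Lambda$. With (B) and the values of
$\Lambda(\RP)$ and $\Lambda(\T)$, it follows that
\begin{equation}\label{linear}
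\Lambda(M)\ge\max\left(12\pi,\ c\,|\chi(M)|\right)\qquad\hbox{for }M\ne{\mathbb S}^2 .
\end{equation}
Second, the proposition holds for the four surfaces with $\chi(M)\ge0$, since each of them
has a smooth maximal metric.

Now let $\chi(M)<0$. Let $h$ be a hyperbolic metric with $\mathcal D(h)\le\pi$, and let $V$
be an optimal potential. By (\ref{linear}), $m(V)\ge c|\chi(M)|$. We claim that there is an
absolute constant $c_0\in(0,1]$ such that $V(0)\ge c_0$ in some conformal disc.

Suppose that $V(0)<c_0$ in every conformal disc. By (C), outside the parts $\{|y|<L-1\}$ of
the collars we have $V\le Cc_0$ with respect to $h$. So this region carries a mass of at most
$Cc_0|\chi(M)|$. The rest of $M$ is, up to a null set, a union of at most $6|\chi(M)|$ flat
cylinders $Z=(\mathbb R/2\pi\mathbb Z)\times(0,L-1)$. Flat unit discs centered in $Z$ embed in
the collar, so $V\le c_0$ on $Z$ in the flat coordinates.

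Call an open set $\Omega$ \emph{subcritical} if $Q_V\ge0$ on $H^1_0(\Omega)$. Of two disjoint
open sets, at least one is subcritical. Let $y_0$ be the supremum of the numbers $y$ such that
the part of $Z$ below height $y$ is subcritical. Then the parts of $Z$ below and above $y_0$
are both subcritical.

Consider one of these two cylinders, and put $R=c_0^{-1/2}$. The points within distance $R$ of
its ends carry a mass of at most $4\pi Rc_0$. If there are other points, we test $Q_V$ with the
function which equals $1$ on them and decreases linearly to $0$ at the ends. This shows that
they carry a mass of at most $4\pi/R$. Altogether,
$$m(V)\le C\sqrt{c_0}\,|\chi(M)|,$$
which is a contradiction if $c_0$ is small enough. The claim is proved.

Lemma \ref{pick}, with $\nu=\min(c_0/8,v_0/4)$, now provides a conformal disc satisfying the
hypothesis of Proposition \ref{insert} with the absolute constant $\mu=\pi\nu/32$. Hence
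$\Lambda(M\#\RP)$ and $\Lambda(M\#\T)$ are at least $\Lambda(M,[h])+\delta(\mu)$. Letting
$\mathcal D(h)$ tend to zero ends the proof. \qed

\medskip

In the next three subsections $(M,h)$ is a closed hyperbolic surface and $V$ is an optimal
potential. We take $\delta=\min(\delta_0/12,\pi)$. The constant $\varepsilon\le\varepsilon_1$
will be subject to finitely many absolute smallness conditions.

\subsection{Proof of Theorem \ref{deficit}(1): short geodesics}

Assume $N\ge1$. Each of the $N$ collars contains the two disjoint annuli $\{0<y<L/2\}$ and
$\{L/2<y<L\}$, where $L\ge1/\varepsilon$. Let $\Gamma_1$ consist of the middle circles of the
first annuli, and $\Gamma_2$ of those of the second ones. Define $\theta_1$ and $\theta_2$ on
these annuli by (\ref{theta}). By Proposition \ref{cut}(b), some piece $M_i$ of $\Gamma_1$ or
$\Gamma_2$ satisfies
$$\Lambda(M,[h])\le\Lambda(M_i)+140\,\varepsilon N .$$

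We claim that $j=\chi(M_i)-\chi(M)\ge N/3$. Let $S_1,S_2,\dots$ be the compact surfaces obtained
by cutting $M$ along the $N$ geodesics themselves, and let $b_l$ be the number of boundary
circles of $S_l$. Then
$$\chi(S_l)\le-1,\qquad b_l\le2-\chi(S_l)\le3|\chi(S_l)|,\qquad N\le\sum b_l .$$
The piece $M_i$ is of one of two kinds. It may be a projective plane coming from a one-sided
geodesic, and then $j=1+|\chi(M)|\ge N/3$. Otherwise it is one of the $S_l$, say $S_1$, closed
up by discs, and then
$$j=b_1+\sum_{l\ge2}|\chi(S_l)|\ge\frac13\sum_lb_l\ge\frac N3 .$$

By (\ref{iter}), $\mathcal D(h)\ge(\delta_0/6-140\varepsilon)N$. This is at least $\delta N$ if
$\varepsilon\le\delta_0/1680$. \qed

\subsection{Proof of Theorem \ref{deficit}(2): small eigenvalues}

We cut along a level set of an eigenfunction, chosen as in the proof of Cheeger's inequality.
Put $\lambda=\lambda_1(M,h)\le\varepsilon$. Let $f$ be a corresponding eigenfunction such that
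$\{f>0\}$ has at most half of the area, and put $I=\int_{f>0}f^2$. For $\tau\in4^{\mathbb Z}$, set
$$\alpha(\tau)=\hbox{area of }\{f>\tau\},\qquad
e(\tau)=\tau^{-2}\int_{\tau<f<4\tau}|df|^2 .$$
Summing over $\tau\in4^{\mathbb Z}$, we have
$$\sum\tau^2\alpha(\tau)\le\tfrac{16}{15}I,\qquad\sum\tau^2e(\tau)\le\lambda I,\qquad
\sum\tau^2\alpha(4\tau)\ge\tfrac1{256}I .$$
So there is a $\tau$ for which $\alpha:=\alpha(4\tau)$ is positive and
$$\alpha(\tau)+e(\tau)/\lambda\le K\alpha,\qquad K=600 .$$

For $k=1,2$, the coarea formula and Sard's theorem give a regular value $s_k$ in the middle third
of $(k\tau,(k+1)\tau)$ such that $\Gamma_k=\{f=s_k\}$ has length at most
$$\frac3\tau\int_{\tau<f<4\tau}|df|\le3\sqrt{e(\tau)\alpha(\tau)}\le3K\sqrt\lambda\,\alpha .$$
Let $\theta_k=\Theta_k(f)$, where $\Theta_k$ is smooth, takes values in $[0,\pi/2]$, is supported in
$(k\tau,(k+1)\tau)$, equals $\pi/2$ near $s_k$, and satisfies $|\Theta_k'|\le6/\tau$. Then
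$\int|d\theta_k|^2\le36K\lambda\alpha$. By Proposition \ref{cut}(b), for one value of $k$ and one
piece $M_i$ of $\Gamma_k$,
\begin{equation}\label{cutf}
\Lambda(M,[h])\le\Lambda(M_i)+36K\lambda\alpha .
\end{equation}

The function $f-s_k$ has a constant sign in the interior of $P_i$. Hence the closure $S$ of
$M\setminus P_i$ contains $\{f>4\tau\}$ or $\{f\le0\}$. In both cases its area is at least $\alpha$.
The boundary of $S$ lies in $\Gamma_k$. If the components $S_l$ of $S$ have $b_l$ boundary circles,
then
$$j=\chi(M_i)-\chi(M)=\sum_l\big(b_l-\chi(S_l)\big)\ge\sum_l\max(0,-\chi(S_l)).$$
Applying (D) to each $S_l$, we get $\alpha\le3K\sqrt\lambda\,\alpha+4\pi j$. If
$3K\sqrt\varepsilon\le\frac12$, it follows that $\alpha\le8\pi j$, and in particular $j\ge1$. Now
(\ref{iter}) and (\ref{cutf}) give
$$\mathcal D(h)\ge\left(\tfrac12\delta_0-288\pi K\varepsilon\right)j .$$
This is at least $\delta$ for $\varepsilon$ small enough. \qed

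\subsection{Proof of Theorem \ref{deficit}(3): the conformal factor}

Assume $\mathcal D(h)<\delta$. By (A), we have to show that $V\le C$ with respect to $h$. By part (1),
$\sys(M,h)>\varepsilon$, and by (\ref{linear}), $m(V)>11\pi$.

Given $x\in M$, identify the ball of center $x$ and radius $\varepsilon/4$ conformally with $D$, so
that $x$ corresponds to $0$. Fix an absolute constant $L$ with $70/L<\pi/128$. Let $\Gamma_1,\Gamma_2$
be the middle circles of the annuli
$$\{e^{-2L}<|z|<e^{-L}\}\qquad\hbox{and}\qquad\{e^{-L}<|z|<1\},$$
and define $\theta_1,\theta_2$ by (\ref{theta}). Each $\Gamma_k$ has two pieces: a sphere containing
$x$, and a copy of $M$.

The piece selected by Proposition \ref{cut}(b) is not the sphere, since
$m(V)>11\pi>\Lambda({\mathbb S}^2)+70/L$. So the last assertion of Proposition \ref{cut}(a) applies to
the inner disc. As $V\ge0$ and $\eta=1$ on $\{|z|<e^{-2L}\}$, it gives
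$$\int_{|z|<e^{-2L}}V\le\frac{70}L<\frac\pi{128} .$$
By Lemma \ref{pick}, $V(0)<2e^{4L}$ in the coordinate $z$. Since $\varepsilon$ and $L$ are absolute
constants, $V(x)\le C$ with respect to $h$. \qed

\subsection{Proof of Theorem \ref{main}}

The conformal class of a maximal metric has deficit zero. Theorem \ref{deficit} therefore gives
$\sys(M,h)>\varepsilon$, $\lambda_1(M,h)>\varepsilon$ and $g\le Ch$.

Let $b(\rho)$ be the $h$-area of the ball of radius $\rho$ about a point $x$. Suppose that $b(\rho+1)$
is at most half of the total area. Consider the $1$-Lipschitz function of the distance to $x$ which
equals $1$ up to distance $\rho$ and $0$ beyond $\rho+1$. Its variance is at least half of its squared
$L^2$ norm, so
$$b(\rho+1)-b(\rho)\ge\tfrac12\,\varepsilon\,b(\rho).$$
Since $b(\varepsilon/2)\ge c$, every ball of radius $C\log(1+|\chi(M)|)$ contains more than half of the
area. Any two such balls meet. This bounds the diameter of $h$, and hence that of $g$. \qed

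\subsection{Proof of Theorem \ref{steps}}

The lower bounds are contained in Proposition \ref{gap}. For the upper bounds, it is enough to consider
surfaces $M$ with $\chi(M)<0$, since the other cases only affect the constant.

Choose $h$ with $\mathcal D(h)<\delta$. By Theorem \ref{deficit}(3), an optimal potential satisfies
$V\le C$. Let $\Gamma$ be a shortest closed geodesic. It is simple. Comparing the area of an embedded
ball with that of $M$, we see that its length $\ell$ is at most $2\operatorname{arccosh}(1+|\chi(M)|)$.

The set of points within distance $1$ of $\Gamma$ has area at most $2\ell\sinh1$. Choose a smooth function
$\eta:M\to[0,1]$ which vanishes near $\Gamma$, equals $1$ outside this set, and satisfies $|d\eta|\le2$.
Proposition \ref{cut}(a) gives a piece $M_i$ with $\Lambda(M,[h])\le\Lambda(M_i)+C\ell$. Thus
\begin{equation}\label{down}
\Lambda(M)\le\Lambda(M_i)+C\log(1+|\chi(M)|).
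\end{equation}
Since $\Gamma$ does not bound a disc, $\chi(M_i)>\chi(M)$.

If $M=\Sigma_{\gamma+1}$, then $M_i$ is orientable of genus at most $\gamma$. So
$\Lambda(M_i)\le\Lambda(\Sigma_\gamma)$, and (\ref{down}) is the required bound.

If $M=N_{\gamma+1}$, then either $N_\gamma$ is obtained from $M_i$ by adding zero or more cross-caps, or
$\gamma$ is even and $M_i=\Sigma_{\gamma/2}$. In the first case $\Lambda(M_i)\le\Lambda(N_\gamma)$. In the
second case the orientable bound gives
$$\Lambda(M_i)\le\Lambda(\Sigma_{\gamma/2-1})+C\log(\gamma+2)\le\Lambda(N_\gamma)+C\log(\gamma+2).$$
In both cases we conclude by (\ref{down}). \qed

\subsection{On the shape of maximal metrics}

We end with two by-products and with the limits of the method.

\medskip
\noindent\underline{Existence.} By Theorem \ref{deficit}(1) and Mumford's compactness theorem, the classes
with $\mathcal D(h)<\delta$ lie in a compact part of the moduli space. The function $\Lambda(M,[h])$ is
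continuous there, since a small quasiconformal distortion changes Dirichlet integrals by a factor close to
one. Together with (A), this recovers the existence theorem of \cite{P2,KPS}, which we have not used.

\medskip
\noindent\underline{Large increments.} Applied to the class of a maximal metric on $\Sigma_\gamma$,
$\gamma\ge2$, the proof of Theorem \ref{steps} gives
$$\Lambda(\Sigma_\gamma)-\Lambda(\Sigma_{\gamma-1})\le C\,\sys(\Sigma_\gamma,h).$$
So a large increment can occur only if every maximal class in genus $\gamma$ has large systole. We do not know
whether the increments are bounded.

\medskip
\noindent\underline{What is not proved.} The constants above are absolute but have not been computed, and no
new value of $\Lambda(M)$ is determined. We also obtain no lower bound for the conformal factor $g/h$. A
pointwise lower bound fails in genus two, where the maximal metrics of \cite{NS} have conical points. Whether
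conical points occur in higher genus is not decided by our arguments.

\end{document}
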